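\documentclass[11pt,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsfonts,amssymb,amsthm,mathrsfs}
\usepackage[colorlinks=true,linkcolor=magenta,citecolor=cyan]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\vp}{\varphi}
\newcommand{\bA}{{\mathbf A}}
\newcommand{\bF}{{\mathbf F}}
\newcommand{\bG}{{\mathbf G}}
\newcommand{\bP}{{\mathbf P}}
\newcommand{\bQ}{{\mathbf Q}}
\newcommand{\bR}{{\mathbf R}}
\newcommand{\bZ}{{\mathbf Z}}
\newcommand{\sC}{{\mathscr C}}
\newcommand{\sE}{{\mathscr E}}
\newcommand{\sK}{{\mathscr K}}
\newcommand{\sM}{{\mathscr M}}
\newcommand{\sO}{{\mathscr O}}
\newcommand{\sR}{{\mathscr R}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\ev}{\mathrm{ev}}
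\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}

\title{Degree bounds for invariants in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a split reductive group over a field $k$, and let $V$ be a representation of $G$. In characteristic $0$, Derksen has shown that $k[V]^G$ is generated in degrees bounded by a polynomial in the dimension and the weights of $V$. We show that in positive characteristic this fails exponentially for every $G$ other than a torus. On the other hand, we prove that the polynomial bound always holds up to a purely inseparable extension, and that the character variety over $\bZ$ of a free group of rank $N$ has coordinate ring generated in degree $O(N)$. Along the way, we prove Weitzenb\"ock's theorem on invariants of the additive group in all characteristics.
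\end{abstract}

\maketitle

\section{Introduction}

Let $k$ be a field, let $G$ be a split connected reductive $k$-group with split maximal torus $T$, and let $V$ be a finite-dimensional representation of $G$. Fix a basis of $X^*(T)$, and let $d(V)$ be the least positive integer which bounds the Euclidean norms of the weights of $V$. Let $\beta(k[V]^G)$ be the least integer $\beta$ such that $k[V]^G$ is generated in degrees $\leq \beta$. If $k$ has characteristic $0$, then Derksen \cite{Derksen} proved that
\begin{equation}\label{eq:derksen}
\beta(k[V]^G) \leq \dim V \cdot (2d(V))^C
\end{equation}
for a constant $C$ independent of $V$. In positive and mixed characteristic the basic finiteness theorems come with no such bounds. This is true of the theorems of Haboush \cite{Haboush} and Seshadri \cite{Seshadri77}, and of Cotner's theorem \cite{Cotner} on morphisms of character varieties, which extends \cite{Vinberg} and \cite{Martin}. We determine here how much of (\ref{eq:derksen}) survives. Our main result is that it fails whenever $G$ is not linearly reductive, and in particular for $\SL_2$.

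\begin{theorem}\label{theorem:lower}
Suppose that $k$ has characteristic $p > 0$ and that $G$ is not a torus. There is a constant $c > 0$ such that for every sufficiently large $n$ there is a representation $V$ of $G$ with
\[
\dim V \leq n, \qquad d(V) \leq n, \qquad \beta(k[V]^G) \geq \exp(n^c).
\]
\end{theorem}

The failure is purely inseparable, and it does not occur for character varieties of free groups.

\begin{theorem}\label{theorem:upper}
There is a constant $C$, depending only on the root datum of $G$ and the basis of $X^*(T)$, such that the following hold for all $k$ and $V$. Put $d = d(V)$, and let $R \subset k[V]^G$ be the subalgebra generated by the invariants of degree at most $\dim V \cdot (2d)^C$.
\begin{enumerate}
\item There is a power $Q \leq (2d)^C$ of the characteristic exponent of $k$ such that $f^Q \in R$ for every $f \in k[V]^G$. In particular, $V/\!/G \to \Spec R$ is a universal homeomorphism.
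\item If $\mathrm{H}^i(G, k[V]) = 0$ for all $i > 0$, or if $\operatorname{char} k > (2d)^C$, then $R = k[V]^G$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{theorem:character}
Let $G$ be a split reductive group scheme over $\bZ$, with a fixed closed embedding in an affine space. There is a constant $C$ such that for every $N \geq 1$, the coordinate ring $\bZ[G^N]^G$ of the character variety of the free group of rank $N$ is generated by restrictions of polynomials of degree at most $CN$.
\end{theorem}

The closest earlier results known to me are the following.
\begin{enumerate}
\item The bound (\ref{eq:derksen}) improves one of Popov \cite{Popov}. Both use the Reynolds operator and the Cohen--Macaulay property of $k[V]^G$, and neither tool is available in characteristic $p$.
\item For a nontrivial finite group $\Gamma$ and $\dim V \geq 2$, Symonds \cite{Symonds} proved the bound $\beta(k[V]^\Gamma) \leq \dim V \cdot (|\Gamma| - 1)$ in every characteristic. Thus the failure of linear reductivity does not by itself rule out good bounds.
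\item If $k[V]$ has a good filtration, then $k[V]^G$ is Cohen--Macaulay by a theorem of Hashimoto \cite{Hashimoto}. Derksen and Makam \cite{DM17, DM21} used good filtrations to obtain degree bounds for quivers in all characteristics, and for general representations in large characteristic. Theorem~\ref{theorem:upper}(2) is close to these results, but its proof is different. For $N$-tuples of matrices, linear growth in $N$ as in Theorem~\ref{theorem:character} cannot be avoided \cite{DKZ}.
\item Kemper \cite{Kemper} gave an algorithm which computes $k[V]^G$ from a separating subalgebra by taking a purely inseparable closure.
\item Exponential lower bounds in characteristic $0$ are proved in \cite{DM20}. There the group necessarily grows along with the representation.
\end{enumerate}

\begin{remark}
By Theorem~\ref{theorem:upper}(1), the generators of very large degree in Theorem~\ref{theorem:lower} have no effect on the topology of $V/\!/G$. In particular they are invisible to the valuative criterion of properness, on which the argument of \cite{Cotner} is based.
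\end{remark}

Here is the idea behind Theorem~\ref{theorem:lower}. Let $q = p^r$. The kernels of the additive polynomials
\[
\phi_z(t) = t + z_1t^p + \dots + z_{r-1}t^{p^{r-1}} + t^q
\]
form an $(r-1)$-dimensional family of finite subgroups of $\bG_a \subset \SL_2$. These subgroups fix points of representations whose size is only polynomial in $q$, and a covariant must send such a point to a fixed vector. We arrange for this condition to encode an arbitrary system of linear equations over a polynomial ring in $r-1$ variables, in such a way that every solution comes from a covariant. By a theorem of Mayr and Meyer \cite{MM}, solving such a system can require degrees doubly exponential in $r$, hence exponential in a power of $q$.

The representations which encode the system are at first only representations of $\bG_a$, and we pass to $\SL_2$ by means of vector bundles. The same device gives the following theorem.

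\begin{theorem}\label{theorem:weitzenbock}
If $k$ is any field and $V$ is a finite-dimensional representation of $\bG_a$ over $k$, then $k[V]^{\bG_a}$ is finitely generated.
\end{theorem}

In characteristic $0$ this is Weitzenb\"ock's theorem. Seshadri's proof \cite{Seshadri62}, which ours extends, applies in characteristic $p$ to the representations which extend to $\SL_2$, and further cases are treated in \cite{Fauntleroy}. To my knowledge the general case had remained open.\footnote{I recall that a counterexample has been claimed in a preprint of Maguire, which I have not examined. The proof in Section~\ref{section:extending} is one paragraph long.} The analogous statement for $\bG_a^3$ is false over every field \cite{Totaro}.

Theorems~\ref{theorem:upper} and \ref{theorem:character} come from a quantitative form of the valuative method of \cite{Cotner}. The Cartan decomposition shows that a covariant of large degree is integral over a large power of an ideal generated by invariants of small degree. An equivariant Brian\c{c}on--Skoda argument then shows that this covariant is decomposable, provided that certain cohomology groups vanish. Tensoring with the endomorphisms of a Steinberg module of controlled size forces this vanishing, and taking determinants brings us back to invariants.

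\section{Preliminaries}\label{section:prelim}

Representations are finite-dimensional. If a group $H$ acts on a scheme $X$ and $E$ is a representation of $H$, then a \textit{covariant} $X \to E$ is an $H$-equivariant morphism, or equivalently an element of $(\sO(X) \otimes E)^H$. A quantity is \textit{polynomially bounded in $d$} if it is at most $(2d)^C$, where $C$ depends only on the root datum of $G$ and the basis of $X^*(T)$.

We will use the following known results.
\begin{enumerate}
\item[(F1)] \cite[II.4.13--II.4.21]{Jantzen} A \textit{good filtration} of a representation of $G$ is a filtration whose quotients are dual Weyl modules $\nabla(\lambda)$. Representations with a good filtration have no higher cohomology. They are stable under extensions, direct summands, cokernels of injections, and tensor products.
\item[(F2)] \cite[Lemma 2.1 and the proof of Lemma 2.2]{Cotner} Let $A \supset k$ be a DVR with fraction field $K$, and let $v \in V(K)$ satisfy $f(v) \in A$ for all $f \in k[V]^G$. After a local extension of the DVR $A$, there is $g \in G(K)$ with $gv \in V(A)$.
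\item[(F3)] \cite{Bhatt} If $b\colon Y \to X$ is proper and surjective and $X$ is a regular noetherian affine scheme, then $\sO_X \to \mathrm{R}b_*\sO_Y$ has a left inverse in the derived category.
\item[(F4)] \cite{MM, BS} There is an absolute integer constant $c_0 \geq 2$ with the following property. For every $m \geq 1$ there are $f_0, \dots, f_v \in k[x_1, \dots, x_{c_0m}]$ of degree $\leq c_0$, with $v \leq c_0m$, such that $f_0 \in (f_1, \dots, f_v)$ but every identity $f_0 = \sum_{i \geq 1} g_if_i$ has $\max_i \deg g_i \geq 2^{2^m}$. (The $f_i$ are differences of two monomials, so this is a combinatorial statement which does not depend on $k$.)
\item[(F5)] \cite{Kollar} If polynomials $F_j$ of degree $\leq D$ in $v \geq 2$ variables generate the unit ideal and $D \geq 3$, then $1 = \sum_j G_jF_j$ with $\deg G_j \leq D^v$.
\end{enumerate}

There is a central isogeny onto $G$ from the product of a split torus and a simply connected group. Pulling back along it does not change $k[V]^G$, and it changes $d(V)$ by at most a constant factor. In the next two lemmas we assume that $G$ is such a product.

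\begin{lemma}\label{lemma:steinberg}
For every $e \geq 1$ there is a self-dual representation $\St$ of $G$ such that $\St \otimes W$ has a good filtration whenever $d(W) \leq e$. Its dimension is a power of the characteristic exponent of $k$, and both $\dim \St$ and $d(\St)$ are polynomially bounded in $e$. One can take $\St = k$ unless $\operatorname{char} k$ is positive and less than a constant multiple of $e$.
\end{lemma}

\begin{proof}
Let $\rho$ be half the sum of the positive roots. Choose $C_1 \geq 1$, independent of $e$, such that $|\langle \mu, \alpha^\vee\rangle| + |\langle \rho, \alpha^\vee \rangle| \leq C_1e$ for all roots $\alpha$ and all $\mu$ with $|\mu| \leq e$. If $\operatorname{char} k$ is zero or at least $C_1e$, then every composition factor of $W$ is a dual Weyl module \cite[II.5.6]{Jantzen}, and we take $\St = k$.

Otherwise let $q$ be the least power of $\operatorname{char} k$ with $q \geq C_1e$, so that $q \leq (C_1e)^2$. The Steinberg module $\St = \nabla((q-1)\rho)$ is self-dual of dimension $q^{|\Phi^+|}$, where $\Phi^+$ is the set of positive roots \cite[II.3.18]{Jantzen}. For every weight $\mu$ of $W$, the weight $(q-1)\rho + \mu$ is dominant. By the tensor identity and Kempf's vanishing theorem, $\St \otimes W$ is filtered by the modules $\nabla((q-1)\rho + \mu)$.
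\end{proof}

The next proof combines a Koszul argument of Andersen and Jantzen \cite{AJ} with a known observation about tensor products with $\St$; for the latter see \cite{Kildetoft}.

\begin{lemma}\label{lemma:symmetric}
There is an $e$, polynomially bounded in $d(V)$, such that the representation $\St$ of Lemma~\ref{lemma:steinberg} satisfies $\mathrm{H}^i(G, \End(\St) \otimes k[V]) = 0$ for all $i > 0$.
\end{lemma}

\begin{proof}
Let $L_1, L_2, \dots$ be the composition factors of $V^*$, and put $e = d(V)\max_j \dim L_j$. This is polynomially bounded in $d(V)$ by the Weyl dimension formula. Let $\sC$ be the class of representations $W$ such that $\St \otimes W$ has a good filtration. It contains every exterior power $\Lambda^iL_j$, and it is stable under extensions and cokernels of injections. It is also stable under tensor products. Indeed, $\St$ is a direct summand of $\St \otimes \St^* \otimes \St \cong \St^{\otimes 3}$, so $\St \otimes W \otimes W'$ is a direct summand of $\St \otimes (\St \otimes W) \otimes (\St \otimes W')$.

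For $m \geq 1$ we have the finite exact Koszul complex
\[
\cdots \to \Lambda^2L_j \otimes \Sym^{m-2}L_j \to L_j \otimes \Sym^{m-1}L_j \to \Sym^mL_j \to 0,
\]
so $\Sym^m L_j \in \sC$ by induction on $m$. Since $\Sym^m(V^*)$ is filtered by tensor products of such modules, it lies in $\sC$. Thus $\End(\St) \otimes \Sym^m(V^*)$ has a good filtration for all $m$.
\end{proof}

\section{Extending representations of the additive group}\label{section:extending}

Let $B \subset \SL_2$ be the upper triangular subgroup, let $U$ be its unipotent radical, and let $u\colon \bG_a \to U$ be the usual isomorphism.

\begin{proof}[Proof of Theorem~\ref{theorem:weitzenbock}]
Regard $V$ as a representation of $U$. The quotient $Y = \SL_2 \times^U V$ is a vector bundle over $\SL_2/U = \bA^2 \smallsetminus \{0\}$; let $\sE$ be the locally free sheaf of fiberwise linear functions on it. Let $j\colon \bA^2 \smallsetminus \{0\} \to \bA^2$ be the inclusion. The sheaf $j_*\sE$ is coherent and reflexive on a regular surface, so it is locally free \cite[Corollary 1.4]{Hartshorne}. Hence $\Sym^m(j_*\sE)$ is locally free, and so it equals $j_*\Sym^m\sE$. It follows that
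\[
\sO(Y) = \bigoplus_{m \geq 0} \mathrm{H}^0(\bA^2, \Sym^m(j_*\sE))
\]
is a finitely generated $k$-algebra. The group $\SL_2$ acts rationally on $\sO(Y) = k[\SL_2 \times V]^U$ with ring of invariants $k[V]^U$. This ring is finitely generated by the theorem of Nagata and Haboush \cite{Haboush}.
\end{proof}

The action of $\SL_2$ in this proof need not be linear, so for Theorem~\ref{theorem:lower} we need a variant. For the rest of this section and the next, $k$ has characteristic $p > 0$ and $q = p^r$ with $r \geq 2$. Identify $\SL_2/B$ with $\bP^1$ so that $B$ fixes $\infty$, and put $S_a = \mathrm{H}^0(\bP^1, \sO(a))$. As a $U$-module, $S_a$ is the space $k[t]_{\leq a}$ of polynomials of degree $\leq a$, with $(u(\gamma)f)(t) = f(t + \gamma)$. The sections which vanish at $\infty$ form the subspace $k[t]_{<a}$.

A representation $M$ of $U$ is \textit{$q$-graded of length $\ell$} if it is equipped with a grading $M = \bigoplus_{j=0}^\ell M_j$ such that $u(\gamma) = \sum_{i \geq 0} \gamma^{qi}\partial_i$ for operators $\partial_i$ with $\partial_iM_j \subset M_{j-i}$. Letting $\mathrm{diag}(\tau, \tau^{-1})$ act on $M_j$ by $\tau^{-2qj}$ makes $M$ a representation of $B$. The vector bundle $\sM = \SL_2 \times^B M$ on $\bP^1$ is filtered by line bundles $\sO(2qj)$ with $0 \leq j \leq \ell$. Thus
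\[
\wt{M} = \mathrm{H}^0(\bP^1, \sM)
\]
is a representation of $\SL_2$ with even weights, and
\begin{equation}\label{eq:size}
\dim \wt{M} \leq (2q\ell + 1)\dim M, \qquad d(\wt{M}) \leq 2q\ell \qquad (\ell \geq 1).
\end{equation}
Evaluation at $\infty$ is a $B$-equivariant map $\ev\colon \wt{M} \to M$.

\begin{lemma}\label{lemma:lifting}
Let $M$ be $q$-graded, and let $X$ be an affine $k$-scheme with an action of $U$. Suppose that there is a $U$-covariant $X \to S_q$ which takes values in the monic polynomials of degree $q$. Then every $U$-covariant $X \to M$ lifts along $\ev$ to a $U$-covariant $X \to \wt{M}$.
\end{lemma}

\begin{proof}
Since $\mathrm{H}^1(\bP^1, \sO(a)) = 0$ for $a \geq -1$, the map $\ev$ is surjective and its kernel is filtered by the $U$-modules $k[t]_{<2qj}$. Put $A = \sO(X)$. It suffices to show that $\mathrm{H}^1(U, A \otimes k[t]_{<2qj}) = 0$.

The hypothesis says that $A[t] = A \otimes k[t]$ contains a monic polynomial $P$ of degree $q$ which is invariant under the diagonal action of $U$. Division with remainder gives a $U$-stable decomposition
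\[
A[t] = P^{2j}A[t] \oplus (A \otimes k[t]_{<2qj}).
\]
But $k[t]$ is the regular representation of $U$, so $A \otimes k[t]$ has no higher cohomology.
\end{proof}

\section{Encoding linear systems}\label{section:encoding}

Put $E = k^b$, let $L_0, \dots, L_{r-1} \in \End(E)$, and consider the matrix
\[
L(x) = L_0 + x_1L_1 + \dots + x_{r-1}L_{r-1}.
\]
We first replace $L$ by a system which is suitably homogeneous. Let $s$ be a new variable, and put $F = (E \oplus E) \otimes k[s]_{<q}$. For $y = (y_0, \dots, y_r)$, define $A(y) = \sum_{a=0}^r y_aA_a\colon F \to E \otimes k[s]$ by
\[
A(y)(h, h') = \Big(\sum_{a=0}^{r-1} y_as^{p^a}L_a\Big)h - (y_rs^q - y_0s)h'.
\]
Each $A_a$ is homogeneous of degree $p^a$ with respect to $s$. Define $\varepsilon\colon F \to E$ by $\varepsilon(h, h') = h(1)$.

\begin{lemma}\label{lemma:homogenize}
Write $x = (x_1, \dots, x_{r-1})$.
\begin{enumerate}
\item Over any $k$-algebra, if $A(1, x, 1)\eta = 0$ then $L(x)\varepsilon(\eta) = 0$.
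\item If $g \in E \otimes k[x]$ satisfies $L(x)g = 0$, then there is $\eta \in F \otimes k[y]$ such that $A(y)\eta = 0$ and $\varepsilon(\eta(1, x, 1)) = g$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), set $s = 1$. For (2), work over $k[y][1/y_0y_r]$, and let $g_1$ be obtained from $g$ by the substitution $x_a = y_as^{p^a - 1}/y_0$. Then $g_1$ is killed by the operator $\sum_{a<r} y_as^{p^a}L_a$. Let $h$ be the remainder of $g_1$ modulo $y_rs^{q-1} - y_0$. The operator is divisible by $s$, so it sends $h$ to $(y_rs^q - y_0s)h'$ for some $h'$, necessarily of degree $< q$ in $s$. At $y_0 = y_r = s = 1$ the modulus vanishes, so there $h$ equals $g(y_1, \dots, y_{r-1})$. Now take $\eta = (y_0y_r)^j(h, h')$ with $j$ large.
\end{proof}

For $z = (z_1, \dots, z_{r-1})$ we write $z^q = (z_1^q, \dots, z_{r-1}^q)$.

\begin{proposition}\label{prop:encoding}
There is a representation $V$ of $\PGL_2$ with $\dim V \leq 15(r+2)bq^3$ and $d(V) \leq 4q^2$ which has the following property. There are elements $g_j \in E \otimes k[z]$ such that
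\begin{enumerate}
\item $L(z^q)g_j = 0$ and $\deg g_j \leq 2q^2\beta(k[V]^{\PGL_2})$ for all $j$;
\item if $g \in E \otimes k[x]$ satisfies $L(x)g = 0$, then $g(z^q)$ lies in the $k[z]$-span of the $g_j$.
\end{enumerate}
\end{proposition}

\begin{proof}
In Steps 1--4 we prove this with $\SL_2$ in place of $\PGL_2$.\smallskip

\textit{Step 1: the representation.} Let $M = k^{r+2}$, with coordinates $(\xi, y_0, \dots, y_r)$ and action
\[
u(\gamma)(\xi, y) = \Big(\xi + \sum_{a=0}^r y_a\gamma^{qp^a},\ y\Big).
\]
It is $q$-graded of length $q$, where the basis vector belonging to $\xi$ has degree $0$ and the one belonging to $y_a$ has degree $p^a$. Give $F$ the trivial action and the grading by powers of $s$, and put
\[
N = \Big\{(\xi, \eta_0, \dots, \eta_r) \in M \otimes F : \sum_{a=0}^r A_a\eta_a = 0\Big\}.
\]
This is a $U$-submodule of $M \otimes F$. Because $A_a$ has degree $p^a$, it is $q$-graded of length $2q$. Define
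\[
W = \wt{M} \oplus S_q, \qquad V = W \oplus S_1 \oplus \wt{N}^*.
\]
By (\ref{eq:size}), we have $\dim V + 2 \leq 15(r+2)bq^3$ and $d(V) \leq 4q^2$.\smallskip

\textit{Step 2: a family of points of $W$.} Let $Z \subset S_q$ be the affine space of polynomials $w + \phi_z(t)$, where $\phi_z(t) = \sum_{a=0}^r z_at^{p^a}$ and $z_r = 1$; for the moment $z_0$ is a variable. The element $u(\gamma)$ acts on $Z$ by $w \mapsto w + \phi_z(\gamma)$. Hence
\[
\psi\colon Z \to M, \qquad \psi(w, z) = (w^q, z_0^q, \dots, z_r^q)
\]
is a $U$-covariant. By Lemma~\ref{lemma:lifting} it lifts to a $U$-covariant $\wt{\psi}\colon Z \to \wt{M}$.

Extend the action on $Z$ to $B$ by letting $\underline{\tau} = \mathrm{diag}(\tau, \tau^{-1})$ scale $w$ by $\tau^{2q}$ and $z_a$ by $\tau^{2(q - p^a)}$. Then $\psi \circ \underline{\tau} = \tau^{2q^2} \cdot \underline{\tau} \circ \psi$. Replacing $\wt{\psi}$ by a weight component, we may assume that it satisfies the same identity. The weights of $\wt{M}$ are at most $2q^2$, and each coordinate on $Z$ is scaled by $\tau^i$ for some $i \geq 2$. Therefore $\deg \wt{\psi} \leq 2q^2$.

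From now on we set $w = 0$ and $z_0 = 1$. We obtain a map
\[
\iota\colon \bA^{r-1} \to W, \qquad \iota(z) = (\wt{\psi}(0, z), \phi_z)
\]
of degree at most $2q^2$, such that $u(\gamma)$ fixes $\iota(z)$ whenever $\phi_z(\gamma) = 0$.\smallskip

\textit{Step 3: restricting invariants.} Let $\sR \subset k[z] \otimes \Sym \wt{N}$ be the image of $k[V]^{\SL_2}$ under pullback along
\begin{equation}\label{eq:section}
\bA^{r-1} \times \wt{N}^* \to V, \qquad (z, \nu) \mapsto (\iota(z), 1, \nu).
\end{equation}
The ring $\sR = \bigoplus_i \sR_i$ is graded by the degree in $\nu$. It is generated by elements of degree at most $2q^2\beta(k[V]^{\SL_2})$ in $z$, so the same is true of the $\sR_0$-module $\sR_1 \subset k[z] \otimes \wt{N}$.

The orbit of $1 \in S_1$ is $\SL_2/U$, and its complement has codimension $2$. Thus evaluation at $1 \in S_1$ identifies $k[V]^{\SL_2}$ with $k[W \oplus \wt{N}^*]^U$. It follows that
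\[
\sR_1 = \{\kappa \circ \iota : \kappa \text{ is a $U$-covariant } W \to \wt{N}\}.
\]
Let $\theta\colon \wt{N} \to E$ be the composite of $\ev$ with $(\xi, \eta_0, \dots, \eta_r) \mapsto \varepsilon(\eta_r)$. We take the $g_j$ to be the images under $\theta$ of the above generators of $\sR_1$. It remains to show that $L(z^q)$ kills $\theta(\sR_1)$, and that $\theta(\sR_1)$ contains $g(z^q)$ for every $g$ as in (2).\smallskip

\textit{Step 4: covariants and solutions.} Let $\kappa\colon W \to \wt{N}$ be a $U$-covariant, and write $\ev(\kappa(\iota(z))) = (\xi, \eta_0, \dots, \eta_r)$. Since $\phi_z' = 1$, the polynomial $\phi_z$ has $q$ distinct roots $\gamma$ in an algebraic closure of $k(z)$. For each of them $u(\gamma)$ fixes $\iota(z)$, so $\sum_a \eta_a\gamma^{qp^a} = 0$. We also have $\sum_a z_a^q\gamma^{qp^a} = \phi_z(\gamma)^q = 0$. Hence the polynomial
\[
\sum_{a=0}^r (\eta_a - z_a^q\eta_r)X^{p^a},
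\]
which has degree less than $q$, vanishes at the $q$ distinct points $X = \gamma^q$. So $\eta_a = z_a^q\eta_r$ for all $a$. The equation defining $N$ now reads $A(1, z^q, 1)\eta_r = 0$, and Lemma~\ref{lemma:homogenize}(1) gives $L(z^q)\theta(\kappa \circ \iota) = 0$.

Conversely, let $g$ be as in (2), and choose $\eta$ as in Lemma~\ref{lemma:homogenize}(2). The map $(\xi, y) \mapsto (\xi, y) \otimes \eta(y)$ is a $U$-covariant $M \to N$. Composing with $W \to \wt{M} \to M$ gives a $U$-covariant $\kappa_0\colon W \to N$. Let $c$ be the coefficient of $t^q$ on $S_q$, regarded as a $U$-invariant function on $W$. Lemma~\ref{lemma:lifting} applies to the open set $\{c \neq 0\}$, so after clearing denominators we find a $U$-covariant $\kappa\colon W \to \wt{N}$ with $\ev \circ \kappa = c^j\kappa_0$ for some $j$. Since $c \circ \iota = 1$, we get $\theta(\kappa \circ \iota) = \varepsilon(\eta(1, z^q, 1)) = g(z^q)$.\smallskip

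\textit{Step 5: passage to $\PGL_2$.} If $p = 2$, then the Frobenius of $\SL_2$ factors through an isogeny $\PGL_2 \to \SL_2$. Pulling $V$ back along it changes neither the invariants nor $d(V)$.

Suppose that $p$ is odd. Write $V = V_0 \oplus S_1 \oplus S_q$ with $V_0 = \wt{M} \oplus \wt{N}^*$. Then $V' = V_0 \oplus S_2 \oplus S_{q+1}$ is a representation of $\PGL_2$, and
\[
\mu\colon V \to V', \qquad \mu(v, l, f) = (v, l^2, lf)
\]
is $\SL_2$-equivariant. Its composite with (\ref{eq:section}) still has degree at most $2q^2$ in $z$. So it is enough to show that $k[V']^{\PGL_2}$ maps onto $\sR$.

Let $\Res$ denote the resultant of binary forms, normalized so that $\Res(1, f) = c(f)$ for $1 \in S_1$, and let $\Delta$ be the discriminant on $S_{q+1}$. Put
\[
\Sigma = \{(l, f) \in S_1 \times S_q : \Res(l, f) = 1,\ \Delta(lf) \neq 0\}.
\]
Multiplication $\Sigma \to \{\Delta \neq 0\}$ is finite \'etale, being a $\boldsymbol{\mu}_{q-1}$-torsor over the covering which selects a root. Given $h \in k[V]^{\SL_2}$, the trace along this map defines an invariant regular function on the open set $\{\Delta \neq 0\}$ of $V'$:
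\[
h'(v, a, P) = \frac{1}{q-1}\sum_{\substack{(l, f) \in \Sigma \\ lf = P}}\ \sum_{i=1}^{(q-1)/2} \Res(a, f)^i\, h(v, l, f).
\]
Evaluate this at $\mu(v, l_0, f_0)$ with $(l_0, f_0) \in \Sigma$. If $l$ is not proportional to $l_0$, then $l_0$ divides $f$ and $\Res(l_0^2, f) = 0$. The other points of the fiber are $(\lambda l_0, \lambda^{-1}f_0)$ with $\lambda^{q-1} = 1$. There the resultant is $\lambda^{-2}$, so only $\lambda = \pm 1$ contribute. Since $h$ is invariant under $-1 \in \SL_2$, we find that $h' \circ \mu = h$ on $V_0 \times \Sigma$.

The image of (\ref{eq:section}) lies in $V_0 \times \Sigma$. The pullback of $\Delta$ to it is a polynomial in $z$ without zeros, hence a nonzero constant $\Delta_0$. For large $j$, the function $(\Delta/\Delta_0)^jh'$ is therefore an element of $k[V']^{\PGL_2}$ with the same image in $\sR$ as $h$.
\end{proof}

The next lemma transports these examples to groups of higher rank.

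\begin{lemma}\label{lemma:transfer}
Suppose that $G$ is simple and adjoint of rank at least $2$. For every nonzero representation $V$ of $\PGL_2$ there is a representation $V'$ of $G$ such that $\beta(k[V']^G) \geq \beta(k[V]^{\PGL_2})$ and such that $\dim V'/\dim V$ and $d(V')$ are polynomially bounded in $d(V)$.
\end{lemma}

\begin{proof}
Let $\SL_2 \to G$ be the homomorphism attached to a long root $\alpha$. There is a root $\alpha'$ with $\langle \alpha', \alpha^\vee \rangle = -1$. The weight spaces of $\Lie G$ with weights in $\alpha' + \bZ\alpha$ form an $\SL_2$-stable direct summand with weights $\pm 1$, which is therefore the standard representation. So we can identify $\Lie G$ with $k^n = k^2 \oplus k^{n-2}$ in such a way that $\SL_2 \to G \to \GL_n$ factors through $H = \GL_2 \times \GL_{n-2}$, with first component the inclusion. Let $H$ act on $V$ through $\GL_2 \to \PGL_2$.

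We first realize $V$ as an $H$-stable direct summand of a representation $W$ of $\GL_n$. For a polynomial representation $E$ of $\GL_2$ which is homogeneous of degree $m$, let $I(E)$ be the space of $\GL_2$-covariants $\Hom(k^n, k^2) \to E$. This is a polynomial representation of $\GL_n$ of degree $m$ and of dimension at most $(m+1)^{2n}\dim E$. The covariants which factor through the projection to $\End(k^2)$ form an $H$-stable direct summand, and evaluation at the identity identifies it with $E$. Put $d = d(V)$. The representation $V \otimes \det^d$ has nonnegative weights, so it is polynomial \cite[II.A.3]{Jantzen}, of degree $2d$. We take $W = I(V \otimes \det^d) \otimes I(\det^d)^*$.

Now put $V' = W \oplus \End(k^n)$, which has the required size. Let $e \in \End(k^n)$ be the projection onto $k^2$. The map $V \to V'$, $v \mapsto (v, e)$ is $\SL_2$-equivariant, so it induces a homomorphism $k[V']^G \to k[V]^{\PGL_2}$ which does not increase degrees. We claim that its restriction to $k[V']^{\GL_n}$ is already surjective, which will prove the lemma.

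Let $h \in k[V]^{\PGL_2}$. Composing with the projection $W \to V$ gives an $H$-invariant function on $W$, and hence a $\GL_n$-invariant function $h_1$ on $W \times \GL_n/H$. Let $S$ be the space of monic polynomials of degree $n$, and map $V'$ to $S$ by the characteristic polynomial on $\End(k^n)$. Let $S' \to S$ be the affine \'etale morphism which classifies factorizations into coprime monic factors of degrees $2$ and $n-2$. The kernels of the two factors decompose $k^n$, and this gives an equivariant morphism $S' \times_S V' \to W \times \GL_n/H$. By flat base change, the pullback of $h_1$ has the form $\sum_i a_i \otimes f_i$ with $a_i \in \sO(S')$ and $f_i \in k[V']^{\GL_n}$. If $s_0 \in S'(k)$ is the factorization $(X-1)^2 \cdot X^{n-2}$, then $\sum_i a_i(s_0)f_i$ restricts to $h$.
\end{proof}

\section{Bounding covariants}\label{section:covariants}

In this section $k$ is algebraically closed, of any characteristic. We fix a representation $V$ of $G$, and we put $d = d(V)$ and $l = \dim T$. The first lemma combines Derksen's use of the degree of an orbit \cite{Derksen} with Haboush's use of the determinant \cite{Haboush}.

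\begin{lemma}\label{lemma:nullcone}
There is an integer $\sigma$, polynomially bounded in $d$, and there are homogeneous invariants $f_1, \dots, f_s$ with degrees in $[1, \sigma]$ and with $s \leq \sigma\dim V$, such that $k[V]^G$ is finite over $k[f_1, \dots, f_s]$.
\end{lemma}

\begin{proof}
We may assume that Lemma~\ref{lemma:steinberg} applies to $G$. Let $v \in V(k)$ be a point at which some homogeneous invariant of positive degree is nonzero. Then the orbit closure $Z = \overline{Gv}$ does not contain $0$. Put $g = \dim G$. In the usual coordinates on the big cell, the matrix coefficients of $V$ are Laurent polynomials with exponents in $[-d, d]$ for the torus variables and in $[0, 2d]$ for the root variables. So the projective closure of $Z$ is dominated by $\bP^g$ through forms of degree $2gd$. By B\'ezout's theorem its degree is at most $\delta = (2gd)^g$. An irreducible projective variety of degree $\leq \delta$ is set-theoretically an intersection of hypersurfaces of degree $\leq \delta$. Thus, if $W_1$ denotes the space of polynomials of degree $\leq \delta$ which vanish on $Z$, evaluation at $0$ gives an exact sequence of representations
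\[
0 \to W_0 \to W_1 \to k \to 0.
\]

Take $\St$ as in Lemma~\ref{lemma:steinberg} for $e = d\delta$. Then $\mathrm{H}^1(G, \End(\St) \otimes W_0) = 0$. Hence there is a covariant $\vp\colon V \to \End(\St)$ of degree $\leq \delta$ with $\vp(0) = 1$ and $\vp(v) = 0$. The invariant $\det \vp$ has degree at most $\sigma = \delta\dim\St$ and separates $v$ from $0$. So the homogeneous invariants with degrees in $[1, \sigma]$ cut out the nullcone.

For each $i \in [1, \sigma]$, a general choice of $\dim V$ invariants of degree $i$ has the same zero locus as the whole space of invariants of degree $i$. Let $f_1, \dots, f_s$ be all of the invariants so chosen. Since $V \to V/\!/G$ is surjective, their only common zero on the cone $V/\!/G$ is the vertex. This gives the finiteness.
\end{proof}

Fix such $f_1, \dots, f_s$. Let $X$ be a smooth connected $k$-variety with an action of $G \times \bG_m$, and let $\pi\colon X \to V$ be a proper equivariant morphism, where $\bG_m$ acts on $V$ by scaling. Then $\sO(X)$ is a finite graded $k[V]$-module. We regard the $f_i$ as functions on $X$, and \textit{we assume that they are not all zero on $X$}. Fix a representation $E$ of $G$, and put
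\[
j_0 = s\sigma + l\,d^{\,l}\,d(E).
\]

The linear programming estimate in the next proof is of the kind known as a weight margin bound; see \cite{BFGOWW}. If $\omega$ is a valuation, then $\omega$ of a vector means the least valuation of its coordinates.

\begin{lemma}\label{lemma:valuative}
Let $\vp\colon X \to E$ be a $G$-covariant which is homogeneous of degree $j \geq j_0$. Let $A \supset k$ be a DVR with valuation $\omega$, and let $x \in X(A)$ be a point such that the $f_i(x)$ are not all zero. Then $\omega(\vp(x)) \geq s\min_i \omega(f_i(x))$.
\end{lemma}

\begin{proof}
We are free to replace $A$ by a local extension of DVRs, extending $\omega$ to a valuation with values in $\bQ$. Let $K$ be the fraction field, put $v = \pi(x)$, and put
\[
\epsilon = \min_i \frac{\omega(f_i(v))}{\deg f_i} \geq 0.
\]
We may assume that $\epsilon = \omega(\lambda)$ for some $\lambda \in K$. All $f_i(\lambda^{-1}v)$ lie in $A$, so by integrality every invariant takes a value in $A$ at $\lambda^{-1}v$. By (F2) we may assume that $A$ is complete and that $\omega(gv) \geq \epsilon$ for some $g \in G(K)$. By the Cartan decomposition, $g = g_1\tau g_2$ with $g_1, g_2 \in G(A)$ and $\tau \in T(K)$. Replacing $x$ by $g_2x$ changes neither side of the desired inequality, so we may assume that $\omega(\tau v) \geq \epsilon$.

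Write $v = \sum_\chi v_\chi$ as a sum of nonzero weight vectors. The existence of $\tau$ shows that the rational polyhedron
\[
\{\nu \in \bR^l : \langle \chi, \nu \rangle \geq \epsilon - \omega(v_\chi) \text{ for all } \chi\}
\]
is nonempty. Let $\nu$ be its point of least norm, which is rational. By minimality and Carath\'eodory's theorem, $\nu = \sum_i a_i\chi_i$, where $a_i \geq 0$ and the $\chi_i$ are linearly independent weights whose inequalities are equalities at $\nu$. Since $\omega(v_{\chi_i}) \geq 0$, we get $|\nu|^2 \leq \epsilon\sum_i a_i$. Complete the $\chi_i$ to a basis of $\bR^l$ using standard basis vectors. Cramer's rule and Hadamard's inequality then give $a_i \leq d^{\,l}|\nu|$. Therefore $|\nu| \leq l\,d^{\,l}\epsilon$.

After extending $A$ once more, choose $\tau' \in T(K)$ with $\omega(\chi(\tau')) = \langle \chi, \nu \rangle$ for all characters $\chi$. Then $\lambda^{-1}\tau'v \in V(A)$, so $\lambda^{-1}\tau'x \in X(A)$ because $\pi$ is proper. By homogeneity, $\omega(\vp(\tau'x)) \geq j\epsilon$. Since $\vp(x) = \tau'^{-1}\vp(\tau'x)$, we conclude that
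\[
\omega(\vp(x)) \geq j\epsilon - d(E)|\nu| \geq s\sigma\epsilon \geq s\min_i\omega(f_i(x)). \qedhere
\]
\end{proof}

Splittings of equivariant maps usually cannot be made equivariant in characteristic $p$. In the following case they can, because the local splittings are unique.

\begin{lemma}\label{lemma:splitting}
If $b\colon Y \to X$ is a proper birational $G$-equivariant morphism from an integral scheme, then $\sO_X \to \mathrm{R}b_*\sO_Y$ has a left inverse in the derived category of $[X/G]$.
\end{lemma}

\begin{proof}
Let $\sC$ be the cone. Since $X$ is normal, the cohomology sheaves of $\sC$ are the sheaves $\mathrm{R}^ib_*\sO_Y$ for $i \geq 1$. The $i$th of these is supported where the fibers of $b$ have dimension $\geq i$, which is a set of codimension at least $i+1$. As $X$ is smooth, $\mathscr{E}xt^a(\mathrm{R}^ib_*\sO_Y, \sO_X) = 0$ for $a \leq i$. Hence $\mathscr{E}xt^a(\sC, \sO_X) = 0$ for $a \leq 0$, and so
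\[
\Ext^1_{[X/G]}(\sC, \sO_X) = \mathrm{H}^0([X/G], \mathscr{E}xt^1(\sC, \sO_X)).
\]
The vanishing of the obstruction to a left inverse can therefore be checked on affine open subsets of $X$, where it holds by (F3).
\end{proof}

The use of a Koszul complex on a blowup in the next proof comes from proofs of the Brian\c{c}on--Skoda theorem; see \cite{LT} and, for a derived version, \cite{MMRS}.

\begin{proposition}\label{prop:covariants}
Suppose that $\mathrm{H}^i(X, \sO_X) = 0$ and $\mathrm{H}^i(G, E \otimes \sO(X)) = 0$ for all $i > 0$. Then the $k[f_1, \dots, f_s]$-module $M = (E \otimes \sO(X))^G$ is generated in degrees less than $j_0$.
\end{proposition}

\begin{proof}
It suffices to show that every homogeneous $\vp \in M$ of degree $\geq j_0$ lies in $\sum_i f_iM$. Let $\sK$ be the tensor product of $E$ with the Koszul complex of $f_1, \dots, f_s$ on $X$, so that $\sK^{-i} = E \otimes \Lambda^i(k^s) \otimes \sO_X$ for $0 \leq i \leq s$. By hypothesis its terms have no higher cohomology on $[X/G]$. Thus
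\[
\mathrm{H}^0([X/G], \sK) = M\Big/\sum_i f_iM.
\]

Let $b\colon Y \to X$ be the normalized blowup of the $G$-stable ideal $(f_1, \dots, f_s)$, and write $\sO_Y(-D)$ for the ideal which the $f_i$ generate on $Y$. By Lemma~\ref{lemma:splitting} and the projection formula, the map $\mathrm{H}^0([X/G], \sK) \to \mathrm{H}^0([Y/G], b^*\sK)$ is injective. So we need only show that $\vp$ dies in the target.

The sheaves $E \otimes \Lambda^i(k^s) \otimes \sO_Y(-(s-i)D)$ form a $G$-stable subcomplex $\sK'$ of $b^*\sK$. It is exact, since locally it is $E$ tensored with the Koszul complex of a sequence generating the unit ideal. Lemma~\ref{lemma:valuative}, applied to the local rings of $Y$ at its points of codimension $1$, shows that $\vp$ is an invariant section of $E \otimes \sO_Y(-sD)$. This sheaf is the degree $0$ term of $\sK'$. Hence the class of $\vp$ comes from $\mathrm{H}^0([Y/G], \sK') = 0$.
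\end{proof}

\section{Proofs of Theorems~\ref{theorem:lower}, \ref{theorem:upper}, and \ref{theorem:character}}\label{section:proofs}

\begin{proof}[Proof of Theorem~\ref{theorem:lower}]
The group $G$ has a simple adjoint quotient. Inflating a representation from this quotient preserves its invariants and changes $d(V)$ by at most a constant factor. So we may assume that $G$ is simple and adjoint.

Let $m$ be large, take $f_0, \dots, f_v$ as in (F4), and put $r = c_0m + 1$ and $q = p^r$. Write $f_i = \sum_\mu c_{i,\mu}\mu$, where $\mu$ runs over the monomials of degree $\leq c_0$. Consider the following linear system in unknowns $g_{i,\mu}$:
\[
g_{i, x_a\mu} = x_ag_{i,\mu} \quad (\deg \mu < c_0), \qquad \sum_{i, \mu} c_{i,\mu}g_{i,\mu} = 0.
\]
Its solutions over $k[x]$ correspond to the relations $\sum_i g_{i,1}f_i = 0$. After padding with zeros, it has the form $L(x)g = 0$ of Section~\ref{section:encoding}, with $b$ bounded by a polynomial in $m$. Let $\lambda$ be the linear form $g \mapsto g_{0,1}$. By (F4) there is a solution with $\lambda(g) = 1$, and every such solution has degree at least $2^{2^m}$.

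Take $V$ and the $g_j$ as in Proposition~\ref{prop:encoding}, and put $D = 2q^2\beta(k[V]^{\PGL_2})$. By part (2) of that proposition, the polynomials $\lambda(g_j)$ generate the unit ideal of $k[z]$. By (F5), some $k[z]$-linear combination $g'$ of the $g_j$ satisfies $\lambda(g') = 1$ and $\deg g' \leq D^{r-1} + D \leq D^r$. Discard from $g'$ all monomials which are not $q$th powers. This operation is $k[z^q]$-linear, so the result has the form $g(z^q)$ with $L(x)g = 0$ and $\lambda(g) = 1$. Therefore $D^r \geq 2^{2^m}$, that is,
\[
\log_2 \beta(k[V]^{\PGL_2}) \geq \frac{2^m}{r} - \log_2(2q^2).
\]

For large $m$, both $\dim V$ and $d(V)$ are at most $q^4$. If $G$ has rank at least $2$, apply Lemma~\ref{lemma:transfer}. In all cases we obtain, for every large $m$, a representation $V_m$ of $G$ such that
\[
\dim V_m \leq p^{Cm}, \qquad d(V_m) \leq p^{Cm}, \qquad \beta(k[V_m]^G) \geq \exp(2^{m/2}),
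\]
with $C$ independent of $m$. Given a large $n$, choose $m$ maximal with $p^{Cm} \leq n$. Then $2^{m/2} \geq n^c$ for $c = 1/(4C\log_2 p)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem:upper}]
The formation of $k[V]^G$ and of $R$ commutes with extension of $k$, so we may assume that $k$ is algebraically closed. We may also assume that $k[V]^G \neq k$, so that Section~\ref{section:covariants} applies with $X = V$. If $k[V]$ has no higher cohomology, then Proposition~\ref{prop:covariants} with $E = k$ gives $\beta(k[V]^G) \leq \sigma^2\dim V + l\,d^{\,l}$. This proves the first case of (2).

For the rest, we may assume that Lemma~\ref{lemma:symmetric} applies to $G$. Take $\St$ as in that lemma, and put $E = \End(\St)$ and $Q = \dim \St$. By Proposition~\ref{prop:covariants}, the covariants $V \to \End(\St)$ are generated over $k[f_1, \dots, f_s]$ by homogeneous covariants $\vp_1, \dots, \vp_v$ of degrees less than $j_0$. Given $f \in k[V]^G$, write $f \cdot \mathrm{id} = \sum_i a_i\vp_i$ with $a_i \in k[f_1, \dots, f_s]$. Taking determinants gives
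\[
f^Q = \det\Big(\sum_i a_i\vp_i\Big).
\]
The coefficients of the polynomial $\det(\sum_i t_i\vp_i)$ in the variables $t_i$ are invariants of degree at most $Qj_0$. So $f^Q$ lies in the algebra generated by the invariants of degree at most $Qj_0$. Both $Q$ and $Qj_0/\dim V$ are polynomially bounded in $d$, which proves (1). If $\operatorname{char} k$ exceeds a polynomial bound in $d$, then $\St = k$ and $Q = 1$. This proves the second case of (2).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem:character}]
Choose a polytope $\Pi \subset X^*(T)_{\bR}$ which is stable under the Weyl group, has its vertices in $X^*(T)$, and contains $0$ in its interior. After replacing $\Pi$ by a multiple, we may assume that the monoid of pairs $(\lambda, m)$, with $\lambda$ a dominant weight in $m\Pi$, is generated by the pairs with $m = 1$. Let $A_m \subset \bZ[G]$ be the largest submodule for right translation whose weights all lie in $m\Pi$, and let $A = \bigoplus_{m \geq 0} A_m$ be the resulting graded ring. We recall the standard properties of this construction; here $k$ is an algebraically closed field.
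\begin{enumerate}
\item The module $A_m$ is finite free and stable under $G \times G$, and its formation commutes with base change to $k$. Moreover $A_m \otimes k$ has a filtration with quotients $\nabla(-w_0\lambda) \boxtimes \nabla(\lambda)$, one for each dominant $\lambda \in m\Pi$, where $w_0$ is the longest element of the Weyl group. See \cite{Donkin} and \cite[II.4.20]{Jantzen}.
\item The variety $\Spec(A \otimes k)$ is the normal reductive monoid with unit group $G_k \times \bG_m$ attached to the cone over $\Pi$. It has an equivariant resolution of singularities $X_1$ with $\sO(X_1) = A \otimes k$ and $\mathrm{H}^i(X_1, \sO) = 0$ for $i > 0$. See \cite[Section 6.2]{BK}.
\end{enumerate}
The multiplication maps $\nabla(\lambda) \otimes \nabla(\mu) \to \nabla(\lambda + \mu)$ are surjective \cite[II.14.20]{Jantzen}. Hence $A \otimes k$ is generated in degree $1$ for all $k$, and therefore so is $A$.

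Let $G$ act on $A$ by conjugation. By (1) and (F1), each graded piece of $A^{\otimes N} \otimes k$ has a good filtration. Put $V = ((A_1 \otimes k)^*)^N$ and $X = X_1^N$. The natural map $X \to V$ is proper. Its image is not contained in the nullcone, because $1 \in A_1$ is invariant. So Proposition~\ref{prop:covariants} applies with $E = k$. Since $d(V)$ is independent of $N$ and $k$, and $\dim V$ is linear in $N$, the ring $(A^{\otimes N} \otimes k)^G$ is generated in degrees at most $C_1N$, with $C_1$ independent of $N$ and $k$.

Let $P$ be a graded piece of $A^{\otimes N}$. The group $\mathrm{H}^1(G, P)$ is finitely generated, and its reduction modulo any prime $p$ embeds in $\mathrm{H}^1(G, P/p) = 0$. So it vanishes, and $(A^{\otimes N})^G \otimes \bF_p = (A^{\otimes N} \otimes \bF_p)^G$ for all $p$. By Nakayama's lemma in each degree, $(A^{\otimes N})^G$ is generated in degrees at most $C_1N$. Finally, $\bZ[G] = \bigcup_m A_m$, so $(A^{\otimes N})^G \to \bZ[G^N]^G$ is surjective. If the elements of $A_1$ are restrictions of polynomials of degree $\leq C_2$, then $C = C_1C_2$ has the required property.
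\end{proof}

\begin{remark}
I do not know whether $\beta(k[V]^G)$ is always bounded above by the exponential of a polynomial in $\dim V$ and $d(V)$, which would show that Theorem~\ref{theorem:lower} is sharp up to the value of $c$. Nor do I know whether (\ref{eq:derksen}) holds for simple representations or for binary forms, since the representations of Section~\ref{section:encoding} are built from many extensions.
\end{remark}

\begin{thebibliography}{MMRS25}

\bibitem[AJ84]{AJ}
H.~H. Andersen and J.~C. Jantzen.
Cohomology of induced representations for algebraic groups.
{\em Math. Ann.}, 269:487--525, 1984.

\bibitem[BFG$^+$19]{BFGOWW}
P.~B\"urgisser, C.~Franks, A.~Garg, R.~Oliveira, M.~Walter, and A.~Wigderson.
Towards a theory of non-commutative optimization: geodesic first and second order methods for moment maps and polytopes.
In {\em Proceedings of FOCS}, 2019.

\bibitem[Bha18]{Bhatt}
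B.~Bhatt.
On the direct summand conjecture and its derived variant.
{\em Invent. Math.}, 212:297--317, 2018.

\bibitem[BK05]{BK}
M.~Brion and S.~Kumar.
{\em Frobenius splitting methods in geometry and representation theory}, volume 231 of {\em Progress in Mathematics}.
Birkh\"auser, 2005.

\bibitem[BS88]{BS}
D.~Bayer and M.~Stillman.
On the complexity of computing syzygies.
{\em J. Symbolic Comput.}, 6:135--147, 1988.

\bibitem[Cot23]{Cotner}
S.~Cotner.
Morphisms of character varieties.
arXiv preprint, 2023.

\bibitem[Der01]{Derksen}
H.~Derksen.
Polynomial bounds for rings of invariants.
{\em Proc. Amer. Math. Soc.}, 129:955--963, 2001.

\bibitem[DKZ02]{DKZ}
M.~Domokos, S.~G. Kuzmin, and A.~N. Zubkov.
Rings of matrix invariants in positive characteristic.
{\em J. Pure Appl. Algebra}, 176:61--80, 2002.

\bibitem[DM17]{DM17}
H.~Derksen and V.~Makam.
Generating invariant rings of quivers in arbitrary characteristic.
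{\em J. Algebra}, 489:435--445, 2017.

\bibitem[DM20]{DM20}
H.~Derksen and V.~Makam.
An exponential lower bound for the degrees of invariants of cubic forms and tensor actions.
{\em Adv. Math.}, 368, 2020.

\bibitem[DM21]{DM21}
H.~Derksen and V.~Makam.
Weyl's polarization theorem in positive characteristic.
{\em Transform. Groups}, 26, 2021.

\bibitem[Don86]{Donkin}
S.~Donkin.
On Schur algebras and related algebras, I.
{\em J. Algebra}, 104:310--328, 1986.

\bibitem[Fau77]{Fauntleroy}
A.~Fauntleroy.
On Weitzenb\"ock's theorem in positive characteristic.
{\em Proc. Amer. Math. Soc.}, 64:209--213, 1977.

\bibitem[Hab75]{Haboush}
W.~J. Haboush.
Reductive groups are geometrically reductive.
{\em Ann. of Math. (2)}, 102:67--83, 1975.

\bibitem[Har80]{Hartshorne}
R.~Hartshorne.
Stable reflexive sheaves.
{\em Math. Ann.}, 254:121--176, 1980.

\bibitem[Has01]{Hashimoto}
M.~Hashimoto.
Good filtrations of symmetric algebras and strong $F$-regularity of invariant subrings.
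{\em Math. Z.}, 236:605--623, 2001.

\bibitem[Jan03]{Jantzen}
J.~C. Jantzen.
{\em Representations of algebraic groups}, second edition.
American Mathematical Society, 2003.

\bibitem[Kem03]{Kemper}
G.~Kemper.
Computing invariants of reductive groups in positive characteristic.
{\em Transform. Groups}, 8:159--176, 2003.

\bibitem[Kil16]{Kildetoft}
T.~Kildetoft.
Decomposition of tensor products involving a Steinberg module.
arXiv:1606.06080, 2016.

\bibitem[Kol88]{Kollar}
J.~Koll\'ar.
Sharp effective Nullstellensatz.
{\em J. Amer. Math. Soc.}, 1:963--975, 1988.

\bibitem[LT81]{LT}
J.~Lipman and B.~Teissier.
Pseudo-rational local rings and a theorem of Brian\c{c}on--Skoda about integral closures of ideals.
{\em Michigan Math. J.}, 28:97--116, 1981.

\bibitem[Mar03]{Martin}
B.~M.~S. Martin.
Reductive subgroups of reductive groups in nonzero characteristic.
{\em J. Algebra}, 262:265--286, 2003.

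\bibitem[MM82]{MM}
E.~W. Mayr and A.~R. Meyer.
The complexity of the word problems for commutative semigroups and polynomial ideals.
{\em Adv. Math.}, 46:305--329, 1982.

\bibitem[MMRS25]{MMRS}
L.~Ma, P.~McDonald, Rebecca R.G., and K.~Schwede.
The Brian\c{c}on--Skoda theorem for pseudo-rational and Du Bois singularities and uniformity in excellent rings.
Preprint, 2025.

\bibitem[Pop81]{Popov}
V.~L. Popov.
Constructive invariant theory.
{\em Ast\'erisque}, 87--88:303--334, 1981.

\bibitem[Ses62]{Seshadri62}
C.~S. Seshadri.
On a theorem of Weitzenb\"ock in invariant theory.
{\em J. Math. Kyoto Univ.}, 1:403--409, 1962.

\bibitem[Ses77]{Seshadri77}
C.~S. Seshadri.
Geometric reductivity over arbitrary base.
{\em Adv. Math.}, 26:225--274, 1977.

\bibitem[Sym11]{Symonds}
P.~Symonds.
On the Castelnuovo--Mumford regularity of rings of polynomial invariants.
{\em Ann. of Math. (2)}, 174:499--517, 2011.

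\bibitem[Tot08]{Totaro}
B.~Totaro.
Hilbert's 14th problem over finite fields and a conjecture on the cone of curves.
{\em Compos. Math.}, 144:1176--1198, 2008.

\bibitem[Vin96]{Vinberg}
E.~B. Vinberg.
On invariants of a set of matrices.
{\em J. Lie Theory}, 6:249--269, 1996.

\end{thebibliography}

\end{document}
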